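\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.08in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ii}{\mathrm i}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cK}{\mathcal K}

\title[The Delsarte bound for $q$-ary and constant-weight codes]
{The Rate of the Delsarte Bound for $q$-ary and Constant-Weight Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the exponential rate of Delsarte's linear programming bound, at
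every relative distance, for codes over every finite alphabet and for binary
constant-weight codes of every relative weight. This extends Salmon's theorem
for unrestricted binary codes. The rates are expressed through theta functions
and elliptic integrals. For example, half rate occurs at distance
$4/9-1/(\sqrt3\pi)$ for ternary codes and at $1-\ln2$ for quaternary codes.

The lower bound adapts Salmon's obstacle problem. His matching upper bound uses
free fermions, whereas ours is built from the solution of the obstacle problem
itself. Reflection arguments show that this solution satisfies two
Cauchy--Schwarz inequalities, and a theorem of Catlin and D'Angelo then turns it
into feasible polynomials.
\end{abstract}

\maketitle
\begingroup\small\tableofcontents\endgroup

\section{Introduction}

A $q$-ary code is a subset of the Hamming space $H(n,q)=\{0,\dots,q-1\}^n$. A
constant-weight code is a subset of the Johnson space $J(n,w)$ of binary words
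with $w$ ones. The distance $\partial$ is Hamming distance on $H(n,q)$ and
\emph{half} the Hamming distance on $J(n,w)$. In either space $X$, the optimum
$D_X(d)$ of Delsarte's linear program~\cite{Del73} bounds the size of a code with
minimum distance $d$.

The classical asymptotic bounds are those of McEliece, Rodemich, Rumsey, and
Welch~\cite{MRRW}, with nonbinary refinements by Aaltonen~\cite{Aal} and
Ben-Haim and Litsyn~\cite{BHL}. In 2026 they were improved by moving
subspaces~\cite{OAI,GJL} and by classical-quantum channels~\cite{AG,ABCR}.
Salmon found the exact rate of the program for $H(n,2)$, first at half
rate~\cite{SalA} and then at every distance, together with the rate for
spheres~\cite[Theorem~1.1]{SalB}. To our knowledge, the rate was unknown for
every $q\ge3$ and for every relative weight other than $1/2$. We determine it for
all Hamming and Johnson spaces.

Throughout, either $X_n=H(n,q)$ with $q\ge2$ fixed, or $X_n=J(n,w_n)$ with
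$w_n\le n/2$ and $w_n/n\to\omega\in(0,\frac12]$. Rates are in nats. The entropy
$h=\lim n^{-1}\ln|X_n|$ and the Plotkin distance $\theta$ are, respectively,
\[
 h=\ln q,\quad\theta=1-\tfrac1q,\qquad\text{or}\qquad
 h=-\omega\ln\omega-(1-\omega)\ln(1-\omega),\quad\theta=\omega(1-\omega).
\]
We describe the answer by giving the distance $\Delta(t)$ at which the rate is
$h-t$, for $0<t<h$. It is an upper envelope of straight lines.

In the Hamming case, let $\beta$ satisfy $\beta+\beta^{-1}=q-2$ and
$|\beta|\le1$. Define integers $[k]$, $k\in\mathbb Z$, by $[0]=0$, $[1]=1$, and
$[k+1]+[k-1]=(q-2)[k]$. For $\rho=e^{-\ell}<1$ with $\rho\le|\beta|$, define
$\varphi$ and the Fourier coefficients $p_k$ by
\begin{equation}\label{eq:phi}
 \varphi(\xi)=\frac{\sum_{k\in\mathbb Z}[k]\rho^{k(k-1)}\xi^{k}}
                   {\sum_{k\in\mathbb Z}[k]\rho^{k(k-1)}\xi^{1-k}},
 \qquad
 \ln|1-\varphi(\rho e^{\ii y})|=\sum_{k\ge0}p_k\cos ky .
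\end{equation}
Put
\begin{align}
 \Delta(t)&=\sup_\rho\frac1{\varphi'(1)}
   \Bigl(\frac{t-p_0}{\ell}-\sum_{k\ge1}\frac{kp_k}{\sinh k\ell}\Bigr)
   &&(0<t\le h/2),\label{eq:plus}\\
 \Delta(h-t)&=\theta-\inf_\rho\frac1{q\rho\varphi'(\rho)}
   \Bigl(\frac{t-p_0}{\ell}-\sum_{k\ge1}\frac{kp_k}{\tanh k\ell}\Bigr)
   &&(0<t<h/2).\label{eq:minus}
\end{align}

In the Johnson case with $\omega<\frac12$, let $K,E$ be the complete elliptic
integrals of modulus $\kappa$, and put
\[
 d\varpi(s)=\frac{(s^2-1+E/K)\,ds}{\sqrt{(1-s^2)\,|s^2-\kappa^2|}},
\]
\begin{equation}\label{eq:johnson}
 \Delta(t)=\sup_{0\le b<\kappa<1}\frac1{1-b}\left[\omega\int_0^bd\varpi
 +\frac1\pi\int_\kappa^1\Bigl(t-\frac12\ln\frac{2(1-b)s}{(s+1)(s-b)}\Bigr)
 d\varpi(s)\right].
\end{equation}
For $\omega=\frac12$, let $\Delta$ be half of the Hamming function for $q=2$.

\begin{theorem}[Main result]\label{thm:main}
For every $q\ge2$, and for every $0<\omega\le\frac12$, the function $\Delta$ is a
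convex increasing bijection from $(0,h)$ to $(0,\theta)$, and
\[
 R_D(\delta):=\lim_{n\to\infty}\frac1n\ln D_{X_n}(\lceil\delta n\rceil)
 =h-\Delta^{-1}(\delta)\qquad(0<\delta<\theta).
\]
In particular, the limit exists and is convex in $\delta$.
\end{theorem}

\begin{corollary}[Half rate]\label{cor:half}
The distance $\delta_q$ at which the $q$-ary rate equals $\frac12\ln q$ is
\begin{gather*}
 \delta_2=\frac12-\frac1\pi,\qquad \delta_3=\frac49-\frac1{\sqrt3\,\pi},\qquad
 \delta_4=1-\ln2,\\
 \delta_q=\sqrt{1-\frac4q}\,
 \Bigl(\frac12+2\sum_{k\ge1}\frac{\beta^{2k}}{1+\beta^k}\Bigr)\qquad(q\ge5).
\end{gather*}
For $q\ge5$, the number
$\tau_q=\min_y\bigl(\frac12+2\sum_{k\ge1}\frac{\beta^k\cos ky}{1+\beta^k}\bigr)
=\frac12-O(1/q)$ is positive, and
\[
 R_D(\delta)=\frac12\ln q-\frac{\ln(1/\beta)}{\sqrt{1-4/q}}\,(\delta-\delta_q)
 \qquad\text{for }|\delta-\delta_q|\le\tau_q\sqrt{1-4/q}.
\]
\end{corollary}

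The value $\delta_2$ is the main result of~\cite{SalA}.

The Bassalygo--Elias inequality turns a constant-weight bound into a bound for
binary codes. By a theorem of Rodemich (see~\cite{Sam}), this never improves on
the binary program. We obtain a range where it loses nothing and a range where it
loses exponentially.

\begin{corollary}[Bassalygo--Elias transfer]\label{cor:elias}
Write $R_D^{2}$ for the binary rate, and $R_D^{\omega},h_\omega$ for the Johnson
rate and entropy. Let $0<\delta<2\omega(1-\omega)$. Then
$R_D^\omega(\delta/2)+\ln2-h_\omega$ equals $R_D^2(\delta)$ if
$\delta\le\delta_2$ and $\omega\ge\frac14$. It is strictly larger if
$\delta>\delta_2$ and $\omega<\frac12$.
\end{corollary}

\begin{remark}[Channel bounds]\label{rem:channels}
The strongest upper bound we know for these codes is the infimum of the Holevo
information over classical-quantum channels with prescribed decoding error. It is
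due to Alrabiah and Guruswami~\cite{AG}, and was extended to all compositions by
Akhiiarov, Boyvalenkov, Cherkashin, and Raigorodskii~\cite{ABCR}. The latter
authors show that it contains the bounds of~\cite{BHL,OAI,GJL}, and that it is the
limit of a hierarchy which improves strictly at every level.
Proposition~\ref{prop:channels} shows that $R_D$ is at most this infimum.
Theorem~\ref{thm:main} therefore gives an explicit bound on code rates that lies
strictly below every level of the hierarchy, for all $0<\delta<\theta$. For
$H(n,2)$ the infimum equals $R_D$~\cite[Remark~1.2]{SalB}. We do not decide whether
this equality persists for $q\ge3$ or $\omega<\frac12$.
\end{remark}

\subsection*{Numerical comparisons}
The table lists the distance at which each curve reaches half rate, to four
decimal places.
\begin{center}
\begin{tabular}{@{}lccccc@{}}
$q$&2&3&4&5&9\\ \hline
First MRRW bound&0.1871&0.2683&0.3161&0.3483&0.4164\\
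Exact LP value $\delta_q$&0.1817&0.2607&0.3069&0.3377&0.4010\\
Gilbert--Varshamov&0.1100&0.1595&0.1893&0.2099&0.2552
\end{tabular}
\end{center}

\subsection*{Methods and their sources}
The passage from a feasible function to a subharmonic function below an obstacle,
and from there to a lower bound by mass concentration, is Salmon's
\cite[Sections~2--3]{SalB}. He proves sharpness by evaluating a separate
construction and observing that the two answers agree. Our main new step is a proof
that the obstacle problem is sharp which does not use its value. It relies on
reflections of the kind used in polarization and the moving plane method;
see~\cite{Bae}. Discretizing a potential and taking powers to obtain positive
coefficients is an idea of Bergweiler and Eremenko~\cite{BE}. Tan and To~\cite{TT}
applied the Catlin--D'Angelo theorem to positivity of coefficients. Here we need
positivity in two bases at once, and in the Johnson case one of them is not a
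monomial basis in any coordinate.

\section{The Delsarte programs}\label{sec:programs}

\begin{definition}[Delsarte program]
Let $X$ be $H(n,q)$ or $J(n,w)$, with $0\le w\le n$. A polynomial
$F(z)=\sum_iF_iz^i$ is \emph{positive definite} for $X$ if
\begin{equation}\label{eq:enumerator}
 F(z)=\frac1{|X|}\sum_{x,y\in X}g(x,y)z^{\partial(x,y)}
\end{equation}
for a real positive semidefinite matrix $g$. It is \emph{doubly positive} if,
moreover, $F\ne0$ and all $F_i\ge0$; in that case $F(0)>0$. The Delsarte value is
\[
 D_X(d)=\inf\Bigl\{|X|\frac{F(0)}{F(1)}:\ F\text{ positive definite},\
 F(1)>0,\ F_i\le0\text{ for }i\ge d\Bigr\}.
\]
\end{definition}

Averaging over isometries, we may take $g$ to depend only on distance, so this is
the usual program. The primitive idempotents $\Pi_j$ generate the cone of such $g$.
By the Krawtchouk and Eberlein formulas~\cite{Del73}, their polynomials are positive
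multiples of
\begin{equation}\label{eq:generators}
 P_j(z)=(1-z)^j(1+(q-1)z)^{n-j},\qquad
 P_j(z)=(1-z)^j\sum_i\binom{w-j}i\binom{n-w-j}iz^i,
\end{equation}
respectively.

We encode positivity by three kinds of Hermitian kernel. In the first two rows
below, $u=(u_0,u_1)$ and $v=(v_0,v_1)$ are nonzero vectors in $\C^2$. In the third
they are pairs of nonzero vectors in $\C^2$.
\[
\begin{array}{l|c|c|c}
 \text{row}&A&B&\cK_F(u,v)\\ \hline
 \text{monomial}&u_0\bar v_0&u_1\bar v_1&A^{\deg F}F(B/A)\\
 \text{Hamming}&u_0\bar v_0+(q-1)u_1\bar v_1&u_0\bar v_0-u_1\bar v_1&A^nF(B/A)\\
 \text{Johnson}&\ip{u_0}{v_0}\ip{u_1}{v_1}&\ip{u_0}{v_1}\ip{u_1}{v_0}&
   \ip{u_0}{v_0}^{n-2w}A^wF(B/A)
\end{array}
\]
On the diagonal $u=v$, the ratio $B/A$ ranges over $[0,\infty]$,
$[-\frac1{q-1},1]$, and $[0,1]$, respectively. The monomial kernel is positive
semidefinite exactly when all $F_i\ge0$.

\begin{lemma}\label{lem:kernel}
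A real polynomial $F$ of degree at most the diameter of $X$ is positive definite for
$X$ if and only if its kernel in the row of $X$ is positive semidefinite.
\end{lemma}
\begin{proof}
In the Hamming case the kernel of $P_j$ is
$q^n(u_0\bar v_0)^{n-j}(u_1\bar v_1)^j$, which proves the claim.

In the Johnson case, write $F$ in the form \eqref{eq:enumerator} with $g$ depending
only on distance, and put $u_x=u_{x_1}\otimes\dots\otimes u_{x_n}$. Then
\[
 \cK_F(u,v)=\frac1{|X|}\sum_{x,y}g(x,y)\ip{u_x}{v_y},
\]
which is positive semidefinite if $g$ is. Conversely, an $S_n$-equivariant map
$\Psi:X\to(\C^2)^{\otimes n}$ is determined by one value in
$\operatorname{Sym}^{n-w}\C^2\otimes\operatorname{Sym}^w\C^2$. It is therefore a
linear combination of maps $x\mapsto u_x$. So if $\cK_F$ is positive semidefinite,
then $\sum g(x,y)\ip{\Psi_x}{\Psi_y}\ge0$. Taking $\Psi_x=\sum_y\Pi_j(x,y)e_y$, with
$e_y$ the standard basis, gives $\operatorname{tr}(g\Pi_j)\ge0$ for every $j$.
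\end{proof}

Let $\D$ be the open unit disc and $\Gamma$ the unit circle. In the Hamming case put
$\iota(z)=(1-z)/(1+(q-1)z)$, which is an involution. Define
\[
\begin{array}{l|c|c|c}
 &\Sigma&a&c\\ \hline
 \text{Hamming}&\iota(\Gamma)=\{2\Re z+(q-2)|z|^2=0\}&1&1\\
 \text{Johnson}&(-\infty,0]&\omega&1/2
\end{array}
\]
In both cases $\Sigma$ contains $0$ and lies in $\{\Re z\le0\}$, so $|1-z|\ge1$ on
$\Sigma$.

\begin{lemma}\label{lem:closure}
Let $F$ be positive definite for $X$.
\begin{enumerate}
\item The product of $F$ with a positive definite polynomial for another space of
the same family is positive definite, with lengths and weights added.
\item $F(sz)$ is positive definite for $X$ when $0\le s\le1$.
\item $|F(z)|\le F(0)|1-z|^{cn}$ on $\Sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from Lemma~\ref{lem:kernel} and the Schur product theorem. The matrix
$s^{\partial(x,y)}$ is a principal submatrix of a tensor power of a positive
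semidefinite matrix, so the same theorem gives (2). In the Hamming case, (3) holds
because $P_j(0)=1$ and $|P_j|=|1-z|^n$ on $\Sigma$. In the Johnson case, let $u$ be the
standard basis of $\C^2$ and $v$ its rotation through an angle $\alpha$. Then
$\cK_F(u,v)=\cos^n\alpha\,F(-\tan^2\alpha)$ and $\cK_F(u,u)=\cK_F(v,v)=F(0)$, so (3) is
the Cauchy--Schwarz inequality.
\end{proof}

\begin{definition}[Cauchy--Schwarz for potentials]
For a subharmonic function $V$ growing like $a\ln|z|$, put
$L_V(u,v)=a\ln|A|+V(B/A)$, adding $(1-2\omega)\ln|\ip{u_0}{v_0}|$ in the Johnson row.
The \emph{Cauchy--Schwarz inequality} for $V$ in a given row is
\begin{equation}\label{eq:CS}
 \Lambda_V(u,v):=L_V(u,u)+L_V(v,v)-2L_V(u,v)\ge0 .
\end{equation}
\end{definition}

If $V-a\ln^+|z|$ is continuous on the Riemann sphere, then $L_V$ is continuous with
values in $[-\infty,\infty)$. It then suffices to check \eqref{eq:CS} on a dense set.

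In the Johnson case we often use the coordinate $x=(1+z)/(1-z)$. It sends $\D$ to the
right half-plane, $\Sigma$ to $(-1,1]$, and $z=\infty$ to $x=-1$.

\begin{lemma}[Johnson asymptotics]\label{lem:theta}
For $0\le j<\omega$, put $x_j=2\bigl(\frac{1-2\omega}{1-2j}\bigr)^2-1$ and call
$x\in[x_j,1]$ the \emph{cut}. Off $\Sigma\cup\{1\}$, the functions
$n^{-1}\ln|P_{\lfloor jn\rfloor}|$ converge to a function $\Theta_j$ with these
properties.
\begin{enumerate}
\item $\Theta_j-j\ln|1-z|$ is continuous on $\C$ and harmonic off the cut, and
$\Theta_j-\omega\ln|z|$ is continuous at $\infty$.
\item $\Theta_j=\frac12\ln|1-z|$ on the cut.
\item For $0<r<1$, $\Theta_j'(r)=y/r-j/(1-r)$, where $y\in(0,\omega-j)$ is continuous
in $(j,r)$. Also $\Theta_0(1)=h$ and $\Theta_0'(1)=\theta$.
\item $\Theta_j$ satisfies \eqref{eq:CS} in the Johnson row whenever the three values
of $B/A$ involved lie in $\C\setminus(\Sigma\cup\{1\})$.
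\end{enumerate}
\end{lemma}
\begin{proof}
Put $k=\omega-j$ and $l=1-\omega-j$. The equation $y^2=z(k-y)(l-y)$ can be written as
\[
 \frac1z=kl\Bigl(\frac1y-\frac{k+l}{2kl}\Bigr)^2-\frac{(l-k)^2}{4kl}.
\]
Off the cut it has a unique root $y(z)$ with $\Re(1/y)>(k+l)/(2kl)$. Define
\[
 \Theta_j(z)=j\ln|1-z|+k\ln\Bigl|\frac k{k-y}\Bigr|+l\ln\Bigl|\frac l{l-y}\Bigr|.
\]
For $z>0$, Stirling's formula shows that the largest term in \eqref{eq:generators} has
$i/n\to y$. This gives convergence on the positive axis, and (3). The sum in
\eqref{eq:generators} is a transformed Jacobi polynomial with only negative zeros, so
Vitali's theorem extends the convergence to $\C\setminus\Sigma$. Part (1) follows from
the formula. On the cut the two roots are conjugate. Evaluating the quadratic at $k$ and
$l$ then gives $(1-z)|k-y|^2=k^2$ and $(1-z)|l-y|^2=l^2$, which is (2). Part (4) is the
limit of the Cauchy--Schwarz inequality for the kernel of $P_{\lfloor jn\rfloor}$.
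\end{proof}

\section{The obstacle problem and the lower bound}\label{sec:lower}

We use the maximum principle in its extended form, for subharmonic functions that are
bounded above, with finitely many boundary points ignored~\cite[Theorem~3.6.9]{Ran}.

\subsection{The extremal function}

The upper bound will require small gaps in the obstacles, so we allow them from the
start. For $0<\eta<1$, let $\Gamma_\eta=\{z\in\Gamma:|\Im z|\ge\eta\}$. Let
$\Sigma_\eta=\iota(\Gamma_\eta)$ in the Hamming case and $\Sigma_\eta=[-1/\eta,-\eta]$
in the Johnson case. Put $\Gamma_0=\Gamma$ and $\Sigma_0=\Sigma$.

\begin{definition}
For $0\le t\le h$, a subharmonic function $v$ on $\C$ is \emph{admissible} if
$v\le a\ln^+|z|+O(1)$ and
\begin{equation}\label{eq:obstacle}
 v\le0\ \text{ on }\Gamma_\eta,\qquad v\le-t+c\ln|1-z|\ \text{ on }\Sigma_\eta .
\end{equation}
Write $V_{t,\eta}$ for the largest admissible function, and $V_t=V_{t,0}$. A
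\emph{contact point} of $\Gamma_\eta$ or $\Sigma_\eta$ is a point where $V_{t,\eta}$
attains the corresponding bound.
\end{definition}

\begin{lemma}\label{lem:exists}
The function $V_{t,\eta}$ exists, is symmetric under conjugation, and is harmonic off
its contact points. The difference $V_{t,\eta}-a\ln^+|z|$ is continuous on the Riemann
sphere. As $\eta\downarrow0$, $V_{t,\eta}$ decreases pointwise to $V_t$.
\end{lemma}
\begin{proof}
The substitution $v\mapsto v(\frac12+\frac1z)+a\ln|z|$ turns \eqref{eq:obstacle} into a
bound $v\le\psi$, with $\psi$ lower semicontinuous on a compact union of arcs. The
weighted equilibrium theorem~\cite[Theorem~I.1.3]{ST} gives
$V=\text{const}+\int\ln|z-\zeta|\,d\mu(\zeta)$, with $\mu$ of mass $a$ on these arcs,
such that $V\le\psi$ outside a polar set and $V\ge\psi$ on $\operatorname{supp}\mu$. An
arc with a polar set removed is non-thin at every point of the
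arc~\cite[Section~3.8]{Ran}, so both constraints hold everywhere. Thus $V=\psi$ on
$\operatorname{supp}\mu$, where $V$ is then both upper and lower semicontinuous. By the
continuity principle~\cite[Theorem~3.1.3]{Ran}, $V$ is continuous. The maximum principle
off $\operatorname{supp}\mu$ shows that $V$ dominates every admissible function, and
symmetry follows.

The decreasing limit of $V_{t,\eta}$ is subharmonic and at least $V_t$. It satisfies the
constraints for $\eta=0$ at all but finitely many points, hence everywhere by
non-thinness. So it equals $V_t$.
\end{proof}

In the Hamming case $\iota$ exchanges the two constraints. Since
$1-\iota(z)=qz/(1+(q-1)z)$, we obtain the MacWilliams identity
\begin{equation}\label{eq:dual}
 V_{h-t,\eta}(z)=V_{t,\eta}(\iota(z))+\ln|1+(q-1)z|+t-h .
\end{equation}

\subsection{A reflection lemma}

For $0<\gamma<\pi$, let $\sigma_\gamma(z)=e^{2\ii\gamma}\bar z$. This is the reflection in
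the boundary of the half-plane $\mathbb H_\gamma=\{\gamma-\pi<\arg z<\gamma\}$. That
half-plane contains $(0,\infty)$ and misses $(-\infty,0]$. On it,
$|\arg\sigma_\gamma z|\ge|\arg z|$ for principal arguments.

\begin{lemma}\label{lem:reflection}
Let $\Omega$ be $\C$ or $\D$. Let $W$ be subharmonic on $\Omega$, continuous on its
closure in $\C$, and symmetric under conjugation. Let $T\subseteq\Gamma$ be closed. If
$\Omega=\D$, assume $T=\Gamma$. If $\Omega=\C$, assume that $W-a\ln^+|z|$ is bounded.
Suppose that $W$ is harmonic on $\{z\in\Omega:\Re z>0\}\setminus T$, and that
\begin{equation}\label{eq:boundary-order}
 W(e^{\ii\alpha'})\le W(e^{\ii\alpha})\qquad\text{whenever }e^{\ii\alpha}\in T
 \text{ and }|\alpha|\le|\alpha'|\le\pi-|\alpha|.
\end{equation}
Then $W(z)\le W(|z|)$. Consequently $W(e^\tau)$ is convex and nondecreasing in $\tau$.
\end{lemma}
\begin{proof}
On the right half of $\Omega$ with $T$ removed, $W(-\bar z)-W(z)$ is bounded and
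subharmonic. It vanishes on the imaginary axis, and it is nonpositive on $T$ by
\eqref{eq:boundary-order}. Hence it is nonpositive. It follows that
\[
 Y(z^2)=\max\{W(z),W(-z)\}
\]
defines a subharmonic function $Y$ with $Y(z^2)=W(z)$ for $\Re z\ge0$. In particular, $Y$
is harmonic off $(-\infty,0]$ and $T'=\{z^2:z\in T,\ \Re z>0\}$.

The function $Y\circ\sigma_\gamma-Y$ is therefore bounded and subharmonic on
$(\Omega\cap\mathbb H_\gamma)\setminus T'$. It vanishes on $\partial\mathbb H_\gamma$, and
it is nonpositive on $T'\cap\mathbb H_\gamma$ by \eqref{eq:boundary-order}. Hence
$Y(re^{2\ii\gamma})\le Y(r)$ for $r>0$, and so $W(z)\le Y(z^2)\le Y(|z|^2)=W(|z|)$. The
last assertion is the three circles theorem.
\end{proof}

Since $\Sigma$ lies in the closed left half-plane, the lemma applies to $V_{t,\eta}$, with
$T$ the contact set of $\Gamma_\eta$. Indeed, the point $e^{\ii\alpha'}$ in
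\eqref{eq:boundary-order} then belongs to $\Gamma_\eta$. Thus
\begin{equation}\label{eq:radial}
 V_{t,\eta}(z)\le V_{t,\eta}(|z|).
\end{equation}

\subsection{The asymptotic lower bound}

Define the slope $S(t)=\sup_{0<r<1}V_t(r)/\ln r$.

\begin{lemma}\label{lem:slope}
We have $V_t(0)=-t$, $V_t(1)=0$, and $S(t)=V_t'(1-)$. The function $S$ is a convex
increasing homeomorphism from $[0,h]$ to $[0,\theta]$.
\end{lemma}
\begin{proof}
The constant $-t$ is admissible, so $V_t(0)=-t$ and $V_0=0$ on $\D$. In the Hamming case,
\eqref{eq:dual} then gives $V_h(r)=\ln(1+(q-1)r)-h$ on $[0,1]$.

In the Johnson case $\Theta_0\le h$ on $\Gamma$, because $P_0$ has nonnegative
coefficients. Also $\Theta_0$ satisfies \eqref{eq:CS} everywhere, by continuity. The
vectors used for Lemma~\ref{lem:closure}(3) give $\Theta_0\le\frac12\ln|1-z|$ on $\Sigma$.
Thus $\Theta_0-h$ is admissible for $t=h$. It is harmonic off the cut, where it equals the
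obstacle, so $V_h=\Theta_0-h$ by the maximum principle.

In both cases $V_h(1)=0$ and $V_h'(1-)=\theta$. Since $V_t\ge V_h$, we get $V_t(1)=0$.
Convexity of $V_t(e^\tau)$ now gives $S(t)=V_t'(1-)\le\theta$.

Averaging admissible functions shows that $V_t$ is concave in $t$, and
$V_t-\varepsilon\le V_{t+\varepsilon}\le V_t$. So $S$ is a supremum of continuous convex
functions. Being finite, it is convex and continuous on $[0,h]$. For $t>0$ we have $V_t<0$
on $\D$, so $S(t)>0=S(0)$. Convexity makes $S$ strictly increasing.
\end{proof}

\begin{theorem}[Lower bound]\label{thm:lower}
If $0<\delta<S(t)$, then $\liminf n^{-1}\ln D_{X_n}(\lceil\delta n\rceil)\ge h-t$.
\end{theorem}
\begin{proof}
Choose $r<1$ with $V_t(r)<\delta\ln r$. Put $n'=n$ in the Hamming case and
$n'=\max\{n,w_n/\omega\}$ in the Johnson case. Suppose $F$ is feasible for
$d=\lceil\delta n\rceil$ and $F(0)\le e^{-n't}F(1)$. Let $M=\sum_i|F_i|\ge F(1)$. By
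Lemma~\ref{lem:closure}(3), the function $\frac1{n'}\ln(|F|/M)$ is admissible. So
\eqref{eq:radial} and Cauchy's estimate give $|F_i|\le Me^{n'V_t(r)}r^{-i}$. The positive
coefficients of $F$ sum to $(M+F(1))/2$, and all have index $i<\delta n$. Hence
\[
 \tfrac12\le d\,e^{n'(V_t(r)-\delta\ln r)},
\]
which fails for large $n$. Thus $D_{X_n}(d)\ge|X_n|e^{-n't}$ for large $n$, and
$n'/n\to1$.
\end{proof}

\section{Solution of the obstacle problem}\label{sec:solution}

\begin{theorem}\label{thm:solution}
For $0<t<h$, we have $S(t)=\Delta(t)$.
\end{theorem}

Imposing equality in \eqref{eq:obstacle} on trial arcs gives a Dirichlet problem whose
solution dominates $V_t$. This yields a lower bound for $S(t)$ that is affine in $t$. We
show that the true contact set is among the trial sets.

\subsection{Hamming spaces}

Put $G(z)=\frac12\ln\bigl((1+(q-1)|z|^2)/q\bigr)$. This function is subharmonic, and
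\begin{equation}\label{eq:G}
 G(z)=G(\iota(z))+\ln|1+(q-1)z|-h/2 .
\end{equation}
So $G=0$ on $\Gamma$ and $G=-h/2+\ln|1-z|$ on $\Sigma$. For $t\le h/2$ it follows that
$V_t\ge G$ and that $V_t=0$ on $\Gamma$. For $t=h/2$, every point of $\Sigma$ is also a
contact point.

\begin{lemma}\label{lem:arc}
For $0<t<h/2$, the contact points in $\D$ form a compact, nondegenerate, symmetric arc of
$\Sigma$ through $0$, or possibly all of $\Sigma$ if $q\ge5$.
\end{lemma}
\begin{proof}
Let $u_0=V_t-G$ on $\D$ and $u_0=0$ elsewhere. Since $u_0\ge0$, the function $u_0+G$ is
subharmonic. Put $u=u_0\circ\iota$, which vanishes on
$Z=\{2\Re z+(q-2)|z|^2\le0\}$. On $\Gamma$ we have $u\le h/2-t$, with equality exactly on
the image $T$ of the contact points in $\D$. By \eqref{eq:G}, $u+G$ is subharmonic, and it
is harmonic off $Z\cup T$.

As $G$ is radial, $u\circ\sigma_\gamma-u$ is bounded and subharmonic on
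$\mathbb H_\gamma\setminus(Z\cup T)$. It is nonpositive on $T$. It vanishes on
$\partial\mathbb H_\gamma$, and also on $Z\cap\mathbb H_\gamma$, which $\sigma_\gamma$ maps
into $Z$. Hence $u\circ\sigma_\gamma\le u$ on $\mathbb H_\gamma$. So $u(e^{\ii\alpha})$ is
nonincreasing on $[0,\pi]$, and $T$ is a symmetric arc or the whole circle. The latter
requires $\Sigma\subset\D$, that is, $q\ge5$. If $T$ were a point, then $V_t$ would be
harmonic on $\D$ and hence zero, whereas $V_t(0)=-t$.
\end{proof}

\begin{lemma}[Uniformization]\label{lem:uniformize}
For $0<\rho<|\beta|$, the function $\varphi$ in \eqref{eq:phi} maps $\{\rho<|\xi|<1\}$
conformally onto $\D$ minus a symmetric arc of $\Sigma$, with $\varphi(1)=1$ and
$\varphi(\rho)=0$. Every proper arc as in Lemma~\ref{lem:arc} occurs. For $q\ge5$ and
$\rho=\beta$, we have $\varphi(\xi)=(\xi-\beta)/(1-\beta\xi)$, and the image is the region
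between $\Gamma$ and $\Sigma$.
\end{lemma}
\begin{proof}
For $q\ne4$ put $\mathsf m(z)=(z+\beta)/(1+\beta z)$. If $q\ge5$, it maps the region between
the circles onto $\{\beta<|\xi|<1\}$. If $q\le4$, the circles meet. So as the arc grows, the
inner radius $\rho$ of the annulus equivalent to its complement in $\D$ increases
continuously from $0$ to $|\beta|$.

Let $\phi$ be the conformal map from that annulus with $\phi(1)=1$. Symmetry gives
$\phi(\rho)=0$. By Schwarz reflection, $\phi$ is meromorphic on $\C^*$, with
\[
 \phi(1/\xi)=1/\phi(\xi),\qquad
 \phi(\rho^2/\xi)=-\phi(\xi)/(1+(q-2)\phi(\xi)).
\]
The theta function $\vartheta(\xi)=\sum_k\rho^{k(k-1)}\xi^k$ has simple zeros exactly at
$-\rho^{2\mathbb Z}$, and
$\vartheta(\rho^2\xi)=\vartheta(1/\xi)=\vartheta(\xi)/\xi$.

For $q\ne4$, the function $\Phi=\mathsf m\circ\phi$ satisfies
$\Phi(\rho^2\xi)=\beta^2\Phi(\xi)$, $\Phi(1)=1$, and $\Phi(\rho)=\beta$. Modulo
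$\rho^{2\mathbb Z}$ it has one zero $-\beta_1$, with $\rho<|\beta_1|\le1$, and one pole
$-1/\beta_1$. Hence
\[
 \Phi(\xi)=\xi^j\beta_1\,\vartheta(\xi/\beta_1)/\vartheta(\beta_1\xi)
\]
for an integer $j$. At $\xi=\rho$ this reads $\beta=\rho^j\beta_1$. Since also
$\rho<|\beta|\le1$, we get $j=0$ and $\beta_1=\beta$. Solving for $\phi$ and using
$[k]=(\beta^k-\beta^{-k})/(\beta-\beta^{-1})$ gives \eqref{eq:phi}. At $\rho=\beta$ the
same expression is $\Phi(\xi)=\xi$.

For $q=4$, put $\Phi=(1-\phi)/(1+\phi)$. Then $\Phi(\rho^2\xi)=\Phi(\xi)+2$, $\Phi(1)=0$,
and the only poles are simple ones at $-\rho^{2\mathbb Z}$. These properties force
$\Phi=1-2\xi\vartheta'/\vartheta$, which is \eqref{eq:phi} with $[k]=k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solution} for Hamming spaces]
On the image of $\varphi$, the harmonic function with the boundary values in
\eqref{eq:obstacle} is
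\begin{equation}\label{eq:annulus}
 W(\varphi(e^{-\tau+\ii y}))=\frac{p_0-t}{\ell}\,\tau
 +\sum_{k\ge1}p_k\frac{\sinh k\tau}{\sinh k\ell}\cos ky .
\end{equation}
We have $V_t\le W$, with equality at $z=0$ and $z=1$. So $S(t)\ge W'(1-)$, and
\eqref{eq:dual} gives
\[
 S(h-t)=\theta-V_t'(0+)/q\ge\theta-W'(0+)/q .
\]
For $t<h/2$, the two lemmas provide a $\rho$ with $W=V_t$. Differentiating
\eqref{eq:annulus} at $\tau=0$ and $\tau=\ell$ gives \eqref{eq:plus} and \eqref{eq:minus}.
The case $t=h/2$ follows by continuity, since the right side of \eqref{eq:plus} is convex
and lower semicontinuous.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:half}, given Theorem~\ref{thm:main}]
At $t=h/2$ both circles are in full contact. For $q\le4$ write $\sqrt q=2\cos\gamma$,
reading all formulas as limits when $\gamma=0$. The map
$z=\sin\gamma(1-v)/\sin\gamma(1+v)$ takes the strip $0<\Re v<1$ onto the region between the
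circles that contains $(0,1)$. The boundary values are $0$ on $\Re v=0$, and at
$v=1+\ii y$ they are
\[
 \ln\Bigl|\frac{\sin\gamma v}{\sin\gamma(1+v)}\Bigr|
 =-\int_0^\infty\frac{2\sinh((\pi/\gamma-3)k)\sinh k}{k\sinh(\pi k/\gamma)}
 \cos2ky\,dk .
\]
The harmonic extension multiplies the integrand by $\sinh(2k\Re v)/\sinh2k$. As
$dz/dv=-2\gamma\cot\gamma$ at $v=0$,
\[
 \delta_q=\frac{\tan\gamma}\gamma\int_0^\infty
 \frac{\sinh((\pi/\gamma-3)k)}{\sinh(\pi k/\gamma)\cosh k}\,dk .
\]
For $q=2,3,4$ this equals $\frac1\pi\int_0^1\frac{1-s^2}{1+s^2}ds$,
$\frac{\sqrt3}\pi\int_0^1\frac{1-s^2}{1+3s^2}ds$, and $\int_0^1\frac s{1+s}ds$,
respectively. These are the stated values.

For $q\ge5$ take $\rho=\beta$. Then $p_0=\ln(1+\beta)=(h-\ell)/2$,
$kp_k=\beta^{2k}-\beta^k$, and $1/\varphi'(1)=\sqrt{1-4/q}$. Extend \eqref{eq:annulus} by
$-t+\ln|1-z|$ inside $\Sigma$ and by $\ln|z|$ outside $\Gamma$. The jumps of its derivative
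with respect to $\ln|\xi|$ across $\Sigma$ and $\Gamma$ are
\[
 \pm\frac{t-h/2}\ell+\frac12+2\sum_{k\ge1}\frac{\beta^k\cos ky}{1+\beta^k}.
\]
For $|t-h/2|\le\ell\tau_q$ both are nonnegative, so the extension is admissible and equals
$V_t$. Its slope at $1$ gives both $\delta_q$ and the straight line. Finally, the sequence
$\beta^k/(1+\beta^k)$, $k\ge0$, is strictly convex and tends to zero. Its cosine series is
thus a positive combination of all Fej\'er kernels, including the constant one, and so
$\tau_q>0$.
\end{proof}

\subsection{Johnson spaces}

For $q=2$ the Hamming function $V_t$ is even, and $\ln|1-z|=\frac12\ln|1-z^2|$ on $\Sigma$.
So it equals the Johnson function for $\omega=\frac12$, evaluated at $z^2$. This proves
Theorem~\ref{thm:solution} for $\omega=\frac12$.

For any $\omega$ and $\eta$, put
\begin{equation}\label{eq:U}
 U(x)=V_{t,\eta}(z)-\tfrac12\ln|1-z|,\qquad x=(1+z)/(1-z).
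\end{equation}
This function is subharmonic in the $x$-plane, with an atom of mass $\frac12-\omega$ at
$x=-1$. The difference $U-\frac12\ln|x|$ is bounded near infinity.

\begin{lemma}\label{lem:interval}
Let $\omega<\frac12$, $0<t<h$, and $t\ne\frac12\ln2$. One of the following holds for $V_t$.
\begin{enumerate}
\item The contact set of $\Gamma$ is a proper, nondegenerate, symmetric arc through $1$, and
that of $\Sigma$ is $[-r,0]$ with $0<r<\infty$.
\item All of $\Gamma$ is in contact, and the contact set in $\D$ is $[-r,0]$ with $0<r<1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The half-plane $\mathbb H_\gamma$ misses $\Sigma$. So the maximum principle off the contact
set of $\Gamma$ gives $V_t\circ\sigma_\gamma\le V_t$ on $\mathbb H_\gamma$, and that contact
set is a symmetric arc or all of $\Gamma$. If it were $\{1\}$, the maximum principle off the
contact set of $\Sigma$ would give $V_h+h-t\le V_t$. This is false at $z=1$.

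In the upper half of the $x$-plane, $U$ is harmonic except at those points of the imaginary
axis where it attains its bound $\frac12\ln(|1+x|/2)$. That bound increases with $|\Im x|$.
Comparing $U$ with its reflection in a line $\Im x=\gamma>0$, by the maximum principle above
the line, shows that $U$ is nondecreasing in $\Im x>0$. Hence $U$ is concave along any real
interval near which it is harmonic.

On $(-1,1]$ we have $U\le-t$, with equality at the contact points, including $x=1$. By
concavity there is no gap between two of these points, unless the gap contains $x=0$ and all
of $\Gamma$ is in contact. In case (1) the resulting interval is bounded in the $z$-plane,
because $U(-1)=-\infty$. In case (2) it stops before $z=-1$, because
$U(0)=-\frac12\ln2\ne-t$. If it were a point, the minimum principle would give
$V_t(0)\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solution} for Johnson spaces]
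For $0\le b<\kappa<1$, consider
\[
 x=\frac{s-b/s}{1-b},\qquad\text{that is,}\qquad 1-z=\frac{2(1-b)s}{(s+1)(s-b)} .
\]
For $b=0$ this maps $\{\Re s>0\}$ conformally onto $\D$. For $b>0$ the image is the sphere
minus a symmetric arc of $\Gamma$ through $1$, and $s=b$ corresponds to $z=\infty$. The slit
$[\kappa,1]$ corresponds to an interval $[-r,0]$. Every configuration in
Lemma~\ref{lem:interval} arises in this way.

Let $W$ solve the Dirichlet problem in the slit half-plane with the data
\eqref{eq:obstacle}, and with the singularity $-\omega\ln|s-b|$ if $b>0$. Then $V_t\le W$,
with equality for the true configuration. Thus $S(t)$ is the maximum over $(b,\kappa)$ of the
$z$-derivative $W'(1-)$.

To compute this derivative, put
\[
 Q(s)=\Re\int_0^s\frac{(1-E/K-\zeta^2)\,d\zeta}{\sqrt{(1-\zeta^2)(\kappa^2-\zeta^2)}} .
\]
Here $Q(\kappa)=(1-E/K)K-(K-E)=0$. So $Q$ is harmonic in the slit half-plane, vanishes on its
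boundary, and is asymptotic to $\Re s$. Its inward normal derivative on each side of the slit
is $d\varpi/ds$. At infinity $W\sim C\,\Re(1/s)$, and Green's identity gives
\[
 C=2\omega Q(b)+\frac2\pi\int_\kappa^1W\,d\varpi .
\]
Since $Q(b)=-\int_0^bd\varpi$ and $W'(1-)=-C/(2(1-b))$, this is \eqref{eq:johnson}. The value
$t=\frac12\ln2$ follows because both sides are convex in $t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:elias}, given Theorem~\ref{thm:main}]
Indicate the weight by a superscript. We must compare $S^\omega(t)$ with $S^{1/2}(t)$, and
$\delta_2$ corresponds to $t=\frac12\ln2$. Always $V_t^\omega\le V_t^{1/2}$.

For $t\le\frac12\ln2$ the function $\frac14\ln|z|$ is admissible, so
$V_t^{1/2}\ge\frac14\ln|z|$, with equality on $\Gamma$. Replacing $V_t^{1/2}$ by
$\frac14\ln|z|$ outside $\D$ gives a function that is admissible for every
$\omega\ge\frac14$. So the slopes agree.

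For $t>\frac12\ln2$ we have $V_t^{1/2}(-1)<0$, so the complement of the contact set of
$V_t^{1/2}$ is connected. There $V_t^{1/2}-V_t^\omega$ is nonnegative and superharmonic. If
$\omega<\frac12$ it is unbounded, hence positive. Hopf's lemma at $z=1$ gives
$S^\omega(t)>S^{1/2}(t)$.
\end{proof}

\section{Asymptotic upper bounds}\label{sec:upper}

The bounds in this section do not use Section~\ref{sec:solution}.

\subsection{Upper bounds from doubly positive polynomials}

A doubly positive polynomial for $H(N,q)$ is said to have \emph{length} $N$. One for
$J(n_0,w_0)$ is said to have length $N$, a positive real number, whenever $w_0\le\omega N$
and $n_0-w_0\le(1-\omega)N$.

We use a theorem of Odlyzko and Richmond~\cite{OR}. If $f$ has nonnegative coefficients, of
which the first two and the last two are positive, then the coefficients of $f^m$ are unimodal
for all large $m$.

\begin{proposition}\label{prop:doubly}
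If $f$ is doubly positive of length $N$ and $f'(1)/f(1)<\delta N$, then
\[
 \limsup_{n\to\infty}\frac1n\ln D_{X_n}(\lceil\delta n\rceil)
 \le h+\frac1N\ln\frac{f(0)}{f(1)} .
\]
\end{proposition}
\begin{proof}
The polynomials $1\pm z$ are positive definite for $H(1,q)$ and $J(2,1)$, and the constant $1$
is positive definite for every space. Replacing $f$ by $(1+z)f^k$ with $k$ large changes the
normalized quantities in the statement arbitrarily little. So we may assume that the
Odlyzko--Richmond theorem applies.

Fix $0<s<1$. By Lemma~\ref{lem:closure}, padding with the constant $1$, the polynomial
\[
 F(z)=(1-sz)f(sz)^m
\]
is positive definite for $X_n$, for some $m=n/N-o(n)$. By Hoeffding's inequality, every mode of
the coefficients of $f^m$ is $mf'(1)/f(1)+o(m)$. This is less than $\delta n-1$ for large $n$.
Unimodality now gives $F_i\le0$ for $i\ge\delta n$, so
\[
 D_{X_n}(\lceil\delta n\rceil)\le|X_n|\frac{f(0)^m}{(1-s)f(s)^m}.
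\]
Let $n\to\infty$ and then $s\uparrow1$.
\end{proof}

\subsection{Cauchy--Schwarz inequalities for the extremal function}

\begin{proposition}\label{prop:CS}
For $\eta>0$, the function $V=V_{t,\eta}$ satisfies \eqref{eq:CS} both in the monomial row and
in the row of $X_n$.
\end{proposition}
\begin{proof}
In the monomial row, $|A(u,v)|$ and $|B(u,v)|$ are the geometric means of their diagonal values.
So \eqref{eq:CS} follows from \eqref{eq:radial} and the convexity of $V(e^\tau)$. By
\eqref{eq:dual}, the Hamming row for $V_{t,\eta}$ is the monomial row for $V_{h-t,\eta}$, up to
an additive constant.

It remains to treat the Johnson row. We compare $V$ with one of the functions $\Theta_j$, chosen
according to $(u,v)$.

\emph{Step 1: values on the real line.} We claim that the function $U$ in \eqref{eq:U} satisfies
\begin{equation}\label{eq:order}
 U(x')\le U(x)\qquad\text{for real $x,x'$ with }|x'|\le x .
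\end{equation}
The image of $\Sigma_\eta$ in the $x$-plane is a symmetric interval $[-\lambda,\lambda]$. Fix
$\gamma\ge0$. In $\{\Re x>\gamma\}$, the function $U$ is harmonic except at points of
$(\gamma,\lambda]$ where $U=-t$. Their mirror images $2\gamma-x$ lie in $[-\lambda,\lambda]$,
where $U\le-t$. By the maximum principle, $U(2\gamma-\bar x)\le U(x)$ on this half-plane. Taking
$\gamma=(x+x')/2$ proves \eqref{eq:order}.

\emph{Step 2: ellipses.} For $0\le j<\omega$, parametrize the complement of the cut by
\[
 x=\frac{1+x_j}2+\frac{1-x_j}4\Bigl(s+\frac1s\Bigr),\qquad s\in\D,
\]
and put $W(s)=V-\Theta_j+j\ln|s|$. By Lemma~\ref{lem:theta}(1), the singularities at $z=1$ and
$z=\infty$ cancel. So $W$ is subharmonic on $\D$ and continuous on its closure.

If $\Re s>0$, then $\Re x>(1+x_j)/2\ge0$ and $x\notin[-1,1]$, so $W$ is harmonic there. On
$|s|=1$ we have $W=U$, by Lemma~\ref{lem:theta}(2). Since the midpoint of the cut is
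nonnegative, \eqref{eq:order} implies \eqref{eq:boundary-order}. Lemma~\ref{lem:reflection} now
gives three facts.
\begin{enumerate}
\item[(a)] On each ellipse with foci $x_j$ and $1$, $V-\Theta_j$ is largest at the right vertex.
\item[(b)] On $0<z<1$, $V-\Theta_j$ is convex in $\ln s$, so each critical point is a minimum
over this interval.
\item[(c)] $V-\Theta_0$ is nonincreasing in $z$ on $(0,1)$.
\end{enumerate}

\emph{Step 3: the choice of $j$.} By density, assume that $z_0=B(u,v)/A(u,v)$ is finite and
nonreal, and that the diagonal values $z_u,z_v$ of $B/A$ lie in $(0,1)$. Let $r_j\in(0,1)$ be
the $z$-coordinate of the right vertex of the ellipse in (a) through $z_0$. It is continuous in
$j$ and stays in a compact subset of $(0,1)$.

The derivative $(V-\Theta_j)'(r_j)$ is therefore continuous in $j$. It is nonpositive at $j=0$,
by (c). It is positive for $j$ near $\omega$, by Lemma~\ref{lem:theta}(3) and $V'\ge0$. Choose
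$j$ at which it vanishes. By (a) and (b),
\[
 (V-\Theta_j)(z_0)\le(V-\Theta_j)(r_j)
 \le\min\{(V-\Theta_j)(z_u),(V-\Theta_j)(z_v)\}.
\]
Since $L_V-L_{\Theta_j}=(V-\Theta_j)(B/A)$, we get
$\Lambda_V(u,v)\ge\Lambda_{\Theta_j}(u,v)$. The right side is nonnegative by
Lemma~\ref{lem:theta}(4).
\end{proof}

\subsection{From potentials to polynomials}

Let $\mathcal M$ be $\mathbb P^1$ or $\mathbb P^1\times\mathbb P^1$, according to the row, with
the Fubini--Study distance. The function $\Lambda_V$ is well defined on
$\mathcal M\times\mathcal M$. We need the following special case of the theorem of Catlin and
D'Angelo~\cite{CD}, which is restated in~\cite[Theorem~2.1]{TT}.

\begin{theorem}[Catlin--D'Angelo]\label{thm:CD}
Let $\cK(u,v)$ be a Hermitian polynomial in the homogeneous coordinates $u,\bar v$ of
$\mathcal M$, homogeneous of the same multidegree in each, with $\cK(u,u)>0$. Suppose that, for
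some $\varepsilon>0$,
\[
 \ln\frac{\cK(u,u)\cK(v,v)}{|\cK(u,v)|^2}\ge\varepsilon\operatorname{dist}(u,v)^2 .
\]
Then $\cK^m$ is a positive semidefinite kernel for all large $m$.
\end{theorem}

The displayed inequality contains both of their hypotheses. Off the diagonal it gives the strict
Cauchy--Schwarz inequality. Its quadratic term along the diagonal gives strict
plurisubharmonicity of $\ln\cK(u,u)$ in affine charts.

\begin{proposition}\label{prop:approx}
For $\eta>0$ there are doubly positive polynomials $f$, of lengths $N$, for which
$N^{-1}\ln(f(r)/f(1))$ is arbitrarily close to $V_{t,\eta}(r)-V_{t,\eta}(1)$, uniformly on
$[0,1]$.
\end{proposition}
\begin{proof}
Let $I=[-\frac1{q-1},\infty]$ in the Hamming case and $I=[0,\infty]$ in the Johnson case. Then $I$
contains all diagonal values of $B/A$ in both relevant rows. It is disjoint from the compact set
$Z=\Gamma_\eta\cup\Sigma_\eta\cup\{-2\}$.

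For a probability measure $\nu$ on $Z$ that is symmetric under conjugation, write $L_\nu$ and
$\Lambda_\nu$ for the functions attached to the potential $a\int\ln|z-\zeta|\,d\nu(\zeta)$. Thus
\[
 L_\nu=a\int\ln|B-\zeta A|\,d\nu(\zeta),
\]
with the extra term in the Johnson row. Up to a constant, $V_{t,\eta}$ is the potential of such a
measure $\mu$. By Proposition~\ref{prop:CS}, $\Lambda_\mu\ge0$ in both rows.

In each row, $B+2A$ is a positive definite Hermitian form. In the Johnson row it is a form on
$\C^2\otimes\C^2$, evaluated at $u_0\otimes u_1$ and $v_0\otimes v_1$. So $\Lambda_{\delta_{-2}}$
is at least a positive multiple of $\operatorname{dist}^2$. The same is then true for
$\mu_\varepsilon=(1-\varepsilon)\mu+\varepsilon\delta_{-2}$, for any $0<\varepsilon<1$.

For even $k$, choose real monic polynomials $f_k$ of degree $k$, with zeros in $Z$, whose
normalized zero-counting measures $\nu_k$ tend weakly to $\mu_\varepsilon$. On a neighborhood of
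the diagonal, $B-\zeta A$ does not vanish for any $\zeta\in Z$. Hence
$\Lambda_{\nu_k}\to\Lambda_{\mu_\varepsilon}$ in $C^2$ on a smaller neighborhood. All these
functions are symmetric in $(u,v)$ and vanish on the diagonal, so their gradients vanish there
too. Thus, for large $k$, $\Lambda_{\nu_k}$ is at least a positive multiple of
$\operatorname{dist}^2$ on that neighborhood. The same holds on its compact complement, because
$\Lambda_\nu(u,v)$ is jointly lower semicontinuous in $(\nu,u,v)$.

Regard $f_k$ as a polynomial for $H(k,q)$ or for $J(\lceil k/\omega\rceil,k)$. Its kernels are
positive on the diagonal, since $f_k>0$ on $I$. Moreover $\ln|\cK_{f_k}|=(k/a)L_{\nu_k}$, apart
from a nonnegative multiple of $\ln|\ip{u_0}{v_0}|$ in the Johnson row. That term only strengthens
the inequality in Theorem~\ref{thm:CD}. Applying the theorem in both rows, and then
Lemma~\ref{lem:kernel}, shows that some power $f_k^m$ is doubly positive. It has length
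$m(k/a+O(1))$. Let $k\to\infty$ and then $\varepsilon\downarrow0$.
\end{proof}

\begin{theorem}[Upper bound]\label{thm:upper}
If $\delta>S(t)$, then $\limsup n^{-1}\ln D_{X_n}(\lceil\delta n\rceil)\le h-t$.
\end{theorem}
\begin{proof}
Fix $0<s<1$. By Lemma~\ref{lem:exists} and Proposition~\ref{prop:approx}, there is a sequence of
doubly positive $f$ such that $N^{-1}\ln(f(r)/f(1))\to V_t(r)$ at $r=0$ and $r=s$. Each $f(sz)$ is
doubly positive. By convexity of $\ln f(e^\tau)$,
\[
 \frac{sf'(s)}{Nf(s)}\le\frac{\ln(f(s)/f(1))}{N\ln s}\longrightarrow
 \frac{V_t(s)}{\ln s}\le S(t)<\delta .
\]
Proposition~\ref{prop:doubly}, applied to $f(sz)$, bounds the upper limit by $h+V_t(0)-V_t(s)$.
This tends to $h-t$ as $s\uparrow1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:slope}, $\delta=S(t)$ for a unique $t\in(0,h)$. Apply Theorem~\ref{thm:lower}
with $t'>t$ and Theorem~\ref{thm:upper} with $t'<t$, and let $t'\to t$. The limit exists and equals
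$h-t$. Theorem~\ref{thm:solution} identifies $S$ with $\Delta$.
\end{proof}

\subsection{Comparison with the channel bounds}

We finish by justifying Remark~\ref{rem:channels}. For $H(n,2)$, the next statement is due to
Salmon~\cite[Section~4.1]{SalA}. Consider a channel that sends each letter $i$ to a density matrix
$\varrho_i$, with input law $\pi$ uniform in the Hamming case and $\pi=(1-\omega,\omega)$ in the
Johnson case. Let $\chi$ be its Holevo information in nats, and $p_{\mathrm e}$ the error
probability of its pretty good measurement.

\begin{proposition}\label{prop:channels}
If $p_{\mathrm e}<\delta$ in the Hamming case, or $p_{\mathrm e}<2\delta$ in the Johnson case, then
$R_D(\delta)\le\chi$.
\end{proposition}
\begin{proof}
Let $\bar\varrho=\sum_i\pi_i\varrho_i$. Let $s_0$ be its von Neumann entropy and $s_1$ the average
entropy of the $\varrho_i$, so that $\chi=s_0-s_1$. Fix $\varepsilon>0$. For $x\in X_N$, delete the
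eigenvalues of $\bigotimes_k\varrho_{x_k}$ that exceed $e^{-N(s_1-\varepsilon)}$. Then compress to
the span of the eigenvectors of $\bar\varrho^{\otimes N}$ with eigenvalue at least
$e^{-N(s_0+\varepsilon)}$. Let $\tau$ be the maximally mixed state on that span. Normalize the result
if its trace is at least $\frac12$, and replace it by $\tau$ otherwise. This gives states
\[
 \sigma_x\preceq2e^{N(\chi+2\varepsilon)}\tau .
\]
By the law of large numbers and the gentle measurement lemma, their average trace distance from the
product states tends to zero.

Let $g(x,y)$ be the joint law of a uniform input $x$ and the outcome $y$ of the pretty good
measurement for the $\sigma_x$. With $\bar\sigma$ their average, we have
$g(x,y)=\operatorname{tr}(T_xT_y)$, where
$T_x=|X_N|^{-1}\bar\sigma^{-1/4}\sigma_x\bar\sigma^{-1/4}\succeq0$. Hence
$f(z)=\sum g(x,y)z^{\partial(x,y)}$ is doubly positive, of length $N+o(N)$. It satisfies $f(1)=1$ and
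$f(0)\le2e^{N(\chi+2\varepsilon)}/|X_N|$.

The pretty good measurement commutes with coarse-graining of the labels, and its error does not
decrease under partial trace~\cite[Lemmas~8 and~10]{AG}. So $\Pr(x_k\ne y_k)$ is at most the error for
the $k$th marginal ensemble. By continuity, this is $p_{\mathrm e}+o(1)$, uniformly in $k$. Thus the
mean Hamming distance is at most $N(p_{\mathrm e}+o(1))$, and Proposition~\ref{prop:doubly} gives
$R_D(\delta)\le\chi+2\varepsilon$.
\end{proof}

\end{document}
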